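\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.08in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Sid}{Sid}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
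\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title[Subpolynomial growth of complex BH constants]
{Subpolynomial Growth of Complex Polynomial Bohnenblust--Hille Constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D_m$ be the best constant in the Bohnenblust--Hille inequality for
complex $m$-homogeneous polynomials in any number of variables. We prove that
\[
 D_m\le m^{C/\log\log m}
\]
with an absolute constant $C$. Thus $D_m$ grows more slowly than every
positive power of the degree. The best previous bound, due to Pellegrino and
Teixeira, was $m^{1/2+o(1)}$. The proof divides the degree by a power of
$\log m$ at a bounded average cost. Its main tool is an entropy estimate
obtained by continuing a transport map on the torus to complex times.

The same bound holds for the complex multilinear constants, for which the
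best known growth exponent was $0.211\ldots$. We also sharpen the upper estimate
for homogeneous Sidon constants and the lower estimate for the Bohr radius of
the polydisc.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Dimension-free coefficient inequalities go back to a question of Bohr on
Dirichlet series: how wide can the strip be in which such a series converges
uniformly but not absolutely? Bohnenblust and Hille \cite{BH} showed in 1931
that Bohr's upper bound $1/2$ is attained. For this purpose they proved that
every $m$-homogeneous polynomial $P(z)=\sum_{|\alpha|=m}a_\alpha z^\alpha$ on
$\C^n$ satisfies
\begin{equation}\label{eq:BH}
 \Bigl(\sum_{|\alpha|=m}|a_\alpha|^{q_m}\Bigr)^{1/q_m}
 \le D_m\|P\|_\infty,
 \qquad q_m:=\frac{2m}{m+1},
\end{equation}
where $\|P\|_\infty$ is the supremum of $|P|$ on the polydisc $\D^n$ and $D_m$
does not depend on $n$. From now on $D_m$ is the least such constant.

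Applications of \eqref{eq:BH} depend on the growth of $D_m$. Defant, Frerick,
Ortega-Cerd\`a, Ouna\"ies and Seip \cite{DFOOS} proved $D_m\le C^m$. Bayart,
Pellegrino and Seoane-Sep\'ulveda \cite{BPS} lowered this to
$\exp(O(\sqrt{m\log m}))$. Recently Pellegrino and Teixeira
\cite[Theorem~A]{PT} obtained the first polynomial bound, $D_m\le Km^5$, and
refined it in \cite[Appendix~A]{PT} to
\begin{equation}\label{eq:PT}
 D_m\le\sqrt m\,\exp\bigl(C\sqrt{\log m}\,\log\log m\bigr)
\end{equation}
for large $m$. To our knowledge \eqref{eq:PT} is the best upper bound in the
literature. In the other direction, $\liminf_m D_m\ge2$ by
\cite[Theorem~B]{PT}.

These results leave the growth exponent of $D_m$ somewhere in $[0,1/2]$. We
show that it is zero.

\begin{maintheorem}\label{thm:A}
There is an absolute constant $C$ such that
\[
 D_m\le m^{C/\log\log m}\qquad(m\ge3).
\]
In particular, for every $\varepsilon>0$ there is $K_\varepsilon$ with
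$D_m\le K_\varepsilon m^\varepsilon$ for all $m\ge1$.
\end{maintheorem}

We do not decide whether $(D_m)$ is bounded.

The conclusion is new even for multilinear forms. Let $B_m^{\rm mult}$ be the
least constant such that the $\ell_{q_m}$-norm of the coefficients of a complex
$m$-linear form on $(\ell_\infty^n)^m$ is at most $B_m^{\rm mult}$ times the
norm of the form. The best bound known to us is
$B_m^{\rm mult}\le Cm^{(1-\gamma_{\rm E})/2}$ \cite[Corollary~3.2]{BPS}, where
$\gamma_{\rm E}$ is Euler's constant and the exponent is $0.211\ldots$.

\begin{maintheorem}\label{thm:B}
For $m\ge3$ one has $B_m^{\rm mult}\le m^{C/\log\log m}$.
\end{maintheorem}

The two classical applications of \eqref{eq:BH} improve as well. Let
$\Sid_{m,n}$ be the least constant with
$\sum|a_\alpha|\le\Sid_{m,n}\|P\|_\infty$ for $m$-homogeneous $P$ on $\C^n$.
Let $\mathfrak b_n$ be the Bohr radius of $\D^n$, the largest $r$ such that
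$\sum|a_\alpha|r^{|\alpha|}\le\|P\|_\infty$ for all polynomials $P$ on $\C^n$.

\begin{maintheorem}\label{thm:C}
For $m\ge3$ and $n\ge m^2$,
\[
 \Sid_{m,n}\le m^{C/\log\log m}\sqrt{\frac{n^{m-1}}{(m-1)!}}.
\]
Moreover,
\[
 \limsup_{n\to\infty}\frac{\log n}{\log\log n}
 \Bigl(1-\mathfrak b_n\sqrt{\frac n{\log n}}\Bigr)\le\frac34.
\]
\end{maintheorem}

The last constant is $23/4$ in \cite[Section~9]{PT}, and \eqref{eq:PT} would
give $5/4$.

\medskip
Hypercontractivity allows one to halve the degree at the price of a constant
factor. Since about $\log m$ halvings are needed, this leads to a power of $m$.
We instead divide the degree by about $(\log m/\log\log m)^{1/6}$, still at a
constant price on average. Three ingredients make this possible.

\begin{itemize}[leftmargin=*,itemsep=0.5em]
\item \textbf{Surprisals in place of coefficient norms.}
We draw a random monomial and read its exponents one at a time. Each variable
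that occurs has a \emph{surprisal}: minus the logarithm of its conditional
probability of occurring. A large coefficient norm forces large surprisals. We
then keep a random set of variables and fix the others at a random point of the
torus. The total surprisal drops by about the information that this point
carries on the monomial. The point may have any distribution, because the
supremum norm controls every restriction.

\item \textbf{Transport at complex times.}
Suppose that each variable is rare in the monomials of a bounded polynomial
$g$, in a suitably strong sense. Transport the normalized measure $|g|^2dz$ to
Haar measure. Most of the entropy is removed by very small motions of the
coordinates. Small motions can be continued to a very large disc of complex
times, on which $\|g\|_\infty$ still controls $g$. The two-constants theorem
then shows that $|g|$ changes little along the transport, so the entropy was
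small from the start. This is Proposition~\ref{prop:transport}.

\item \textbf{Pinning and dual polynomials.}
In general some variables are frequent, and which ones may depend on hidden
features of the monomial. We identify them by revealing a small sample of the
exponents. The information carried by the frequent variables is shared among all
the rare ones, so a second sample receives only its proportional part. The
monomials of interest may also carry very little of the $L^2$ mass. We isolate
them by pairing with an auxiliary polynomial supported on them.
\end{itemize}

Several of the tools have a history. Degree reduction by hypercontractivity is
the method of \cite{DFOOS,BPS}, and its iteration along random colorings of
whole coordinates is taken from \cite{PT}. The triangular transport is due to
Knothe \cite{Knothe}, and the decay of entropy along it is a form of McCann's
displacement convexity \cite{McCann}. Bourgain \cite{Bourgain} used the Knothe
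map to study the distribution of polynomials on convex bodies, and Nazarov,
Sodin and Volberg \cite{NSV} proved dimension-free Remez inequalities for bounded
analytic functions. Section~\ref{sec:transport} follows that line of thought.
Revealing a random sample to remove correlations is the pinning method of
Montanari \cite{Montanari} and of Raghavendra and Tan \cite{RT}. Our rarity
hypothesis is a version of the spread condition of \cite{ALWZ}, and our sampling
inequalities are variants of Shearer's lemma \cite{CGFS}. A connection between
Bohnenblust--Hille constants and Fourier entropy appears in \cite{ACKSW}.

Polynomial bounds have recently been proved on the Boolean cube
\cite{Ivanisvili,STV} and on products of cyclic groups \cite{SV}. Our argument
moves points continuously on the torus, and we make no claim about those
settings. For monomials with a bounded number of variables the complex constants
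tend to one; see \cite{CNS}.

\medskip
\noindent\textbf{Notation and conventions.}
Polynomials are complex and analytic, and $a_\alpha(f)$, or simply $a_\alpha$, is
the coefficient of $z^\alpha$ in $f$. Integrals, $L^p$ norms and densities on a
torus refer to normalized Haar measure. The letter $C$ denotes absolute
constants that may change from line to line. We write
$\log_+x=\max\{\log x,0\}$ and often use $\log_+x\le x$.

Coordinates are linearly ordered. The support of a multi-index $\alpha$ is
$S=S(\alpha):=\{v:\alpha_v>0\}$. For a set $A$ of coordinates, $\alpha_A$ is the
restriction of $\alpha$ to $A$, extended by zero, and $\alpha_{<v}$ is its
restriction to the coordinates before $v$. When $A$ is understood we write
$f=\sum_\beta f_\beta(z_{A^c})z^\beta$, with $\beta$ supported in $A$. Averaging
over rotations shows that $\|f_\beta\|_\infty\le\|f\|_\infty$, and that taking a
homogeneous part in any group of variables does not increase the supremum norm.
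If $\mu$ is the law of a random multi-index, $\mu(\alpha_A)$ denotes the marginal
probability. An \emph{$s$-sample} is a random set that contains each coordinate
independently with probability $s$.

Entropy, mutual information and relative entropy are denoted by $H$, $I$ and
$\KL$. With a single argument, $\KL(\nu)$ is taken relative to Haar measure. We
use freely the chain rule, convexity, data processing, the bound
$I(X;Y\mid\theta)\le\E\KL(\law(Y\mid X,\theta)\,\|\,Q_\theta)$ for arbitrary
laws $Q_\theta$, and the variational inequality
\begin{equation}\label{eq:DV}
 \E_P\Phi\le\KL(P\|Q)+\log\E_Q\e^\Phi.
\end{equation}
Ties in finite choices are broken in a fixed order, so all constructions are
measurable.

\part{Subpolynomial Bohnenblust--Hille constants}

\section{Entropic degree reduction and its barrier}\label{sec:entropic}

The proof of Theorem~\ref{thm:A} uses two known facts about polynomials. The
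first is the bound $D_j\le C^j$ of \cite{DFOOS}. The second is the
hypercontractive inequality of Weissler and Bayart \cite{Weissler,Bayart}; see
\cite{DM} for the full range of exponents. If $g$ has degree at most $m$, then
\begin{equation}\label{eq:hyper}
 \|g\|_q\le(q/p)^{m/2}\|g\|_p\qquad(0<p<q<\infty).
\end{equation}
This is usually stated for homogeneous $g$, and the general case follows by
adding a variable. If $\|g\|_2=1$, then \eqref{eq:hyper} and \eqref{eq:DV} with
$\Phi=\log|g|^2$ give
\begin{equation}\label{eq:L4}
 \int|g|^4\le4^m,
 \qquad
 \KL(\nu)\le2\KL\bigl(\nu\,\big\|\,|g|^2\bigr)+2m
\end{equation}
for every probability measure $\nu$ on the torus.

\subsection{Surprisals}

Let $\alpha$ be a random multi-index of bounded degree and let $\theta$ be any
random variable. The \emph{surprisal} of the coordinate $v$ is
\[
 \xi_v(\alpha\mid\theta):=-\log\Pp(v\in S\mid\theta,\alpha_{<v}).
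\]
We write $\xi_v(\alpha)$ when there is no $\theta$. All comparisons between
surprisals come from the inequalities
\begin{equation}\label{eq:two}
 p\log_+\frac rp\le r,
 \qquad
 p\log_+\frac pr\le\kl(p,r)+p
 \qquad(0\le p,r\le1),
\end{equation}
where $\kl$ is the relative entropy of two Bernoulli laws. The second holds
because $(1-p)\log\frac{1-p}{1-r}\ge r-p$. We apply them with
$p=\Pp(v\in S\mid\cG)$ and with $r$ measurable with respect to $\cG$.

\begin{lemma}\label{lem:surprisal}
For all random variables $\theta,\theta'$,
\begin{align}
 H(\alpha\mid\theta)&\le\E\sum_{v\in S}\xi_v(\alpha\mid\theta)+2\E|\alpha|,
 \label{eq:H-xi}\\
 \E\sum_{v\in S}\bigl(\xi_v(\alpha\mid\theta,\theta')
   -\xi_v(\alpha\mid\theta)\bigr)_+&\le\E|S|,
 \label{eq:forget}\\
 \E\sum_{v\in S}\bigl(\xi_v(\alpha\mid\theta)
   -\xi_v(\alpha\mid\theta,\theta')\bigr)_+
 &\le I(\alpha;\theta'\mid\theta)+\E|S|.
 \label{eq:learn}
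\end{align}
If $A$ is an $s$-sample independent of $\alpha$, then
\begin{equation}\label{eq:sample}
 \E\sum_{v\in S\cap A}\bigl(\xi_v(\alpha)-\xi_v(\alpha_A\mid A)\bigr)_+
 \le s\E|S|,
 \qquad
 H(\alpha_A\mid A)\ge sH(\alpha).
\end{equation}
\end{lemma}

\begin{proof}
Condition on $(\theta,\alpha_{<v})$ and let $p$ be the probability that $v\in S$.
The indicator of this event has entropy at most $p\log(1/p)+p$. Comparison with
the weights $2^{-j}$, $j\ge1$, shows that the remaining entropy of $\alpha_v$ is
at most its mean. Summing over $v$ gives \eqref{eq:H-xi}.

The first inequality in \eqref{eq:two} gives \eqref{eq:forget} and, for each
fixed $A$, the first part of \eqref{eq:sample}. The second inequality and the
chain rule give \eqref{eq:learn}. Finally,
$H(\alpha_A)\ge\sum_{v\in A}H(\alpha_v\mid\alpha_{<v})$ for each fixed $A$, and
we average over $A$.
\end{proof}

Let $f$ be $m$-homogeneous, let $\alpha$ be a random exponent with
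$a_\alpha\ne0$, and let $A$ be an independent $s$-sample. In the \emph{plain
restriction} to $A$ we choose $y\in\T^{A^c}$ with density
$|f_{\alpha_A}|^2/\|f_{\alpha_A}\|_2^2$. By \eqref{eq:L4} and
Lemma~\ref{lem:surprisal},
\begin{equation}\label{eq:plain}
 I(\alpha_A;y\mid A)\le2m,
 \qquad
 \E\sum_{v\in S\cap A}\bigl(\xi_v(\alpha)-\xi_v(\alpha_A\mid A,y)\bigr)_+\le4m.
\end{equation}
The retained degree has mean $sm$, so the loss per unit of degree is $O(1/s)$.
An iteration of \eqref{eq:plain} therefore loses at least a multiple of $\log m$,
which corresponds to a power of $m$ in \eqref{eq:BH}. To pass this barrier we
must replace $4m$ by $O(sm)$ for small $s$. We first collect some rough bounds.

\subsection{Two rough bounds}

For a set $T$ of coordinates put
$\pi_T:=\sum_{\alpha:\,T\subset S(\alpha)}|a_\alpha|^2$, and write
$\pi_v=\pi_{\{v\}}$.

\begin{lemma}\label{lem:taylor}
If $f$ is $m$-homogeneous and $\|f\|_\infty\le1$, then for $1\le j\le m$
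\begin{equation}\label{eq:taylor}
 \sum_{|T|=j}\pi_T^{j/(j+1)}\le\exp\frac{m+2j^2\log(Cm)}{j+1}.
\end{equation}
In particular, $\sum_v\sqrt{\pi_v}\le\e^{C_0m}$ with an absolute constant
$C_0\ge1$.
\end{lemma}

\begin{proof}
For $z\in\T^n$ and $w\in\D^n$ we have $|f(z+\zeta w)|\le(1+|\zeta|)^m$. By
Cauchy's estimate on $|\zeta|=1/m$, the $j$-homogeneous Taylor term of $f$ at $z$
has supremum norm at most $\e m^j$. Its square-free coefficients are the
derivatives $\partial^Tf(z)$. Hence
$\sum_{|T|=j}|\partial^Tf(z)|^{q_j}\le(Cm)^{jq_j}$, because $D_j\le C^j$.
Integrate in $z$ and use
$\sqrt{\pi_T}\le\|\partial^Tf\|_2\le\e^{m/(2j)}\|\partial^Tf\|_{q_j}$, which
follows from \eqref{eq:hyper}.
\end{proof}

\begin{lemma}\label{lem:rough}
Let $(f_\theta)$ be a measurable family of polynomials with
$\|f_\theta\|_\infty\le1$, indexed by a probability space. Let $(\theta,\alpha)$
have density $p(\theta,\alpha)$ with respect to the product of that probability
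measure and counting measure. Assume that $|\alpha|$ is bounded and that
$a_\alpha(f_\theta)\ne0$ almost surely, and put
$\ell:=\log\bigl(p(\theta,\alpha)/|a_\alpha(f_\theta)|^2\bigr)$. Then
\[
 \E\sum_{v\in S}\bigl(\xi_v(\alpha\mid\theta)-\ell\bigr)_+
 \le C\,\E\bigl[|\alpha|\log^2(2+|S|)\bigr]+C.
\]
\end{lemma}

\begin{proof}
Consider first the special case in which there is no $\theta$, the polynomial is
$m$-homogeneous, and $|S|=k$ surely. Let $w(k)$ be the least number such that the
left side is at most $w(k)m$ in all such cases, with $w(0)=0$. Put
$b=\e^{C_0m}$. By Lemma~\ref{lem:taylor},
\[
 \E\sum_{v\in S}\e^{\xi_v(\alpha)}\sqrt{\pi_v}\le b,
 \qquad
 \E\sum_{v\in S}\frac{\e^{-\ell}}{\sqrt{\pi_v}}\le b.
\]
Since $(\xi_v-\ell)_+\le2\log b+\e^{\xi_v}\sqrt{\pi_v}/b
+\e^{-\ell}/(b\sqrt{\pi_v})$, we obtain $w(k)\le Ck$.

In the general case, condition on $\theta$, $m:=|\alpha|$ and $k:=|S|$, and
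replace $f_\theta$ by its $m$-homogeneous part. By \eqref{eq:learn}, the change of
surprisals costs at most $H(m,k)+\E k\le C\E m+C$. If $p(\theta,m,k)$ is the
marginal density, then $\ell$ increases by at most
\[
 \log_+\frac1{p(\theta,m,k)}
 \le6\log(m+1)+\frac1{(m+1)^3(k+1)^3p(\theta,m,k)}.
\]
Multiply by $k$, take expectations, and use $k\log(m+1)\le k\log(k+1)+m$. This
gives
\begin{equation}\label{eq:conditioning}
 \E\sum_{v\in S}\bigl(\xi_v(\alpha\mid\theta)-\ell\bigr)_+
 \le\E\bigl[|\alpha|\bigl(w(|S|)+C\log(2+|S|)\bigr)\bigr]+C.
\end{equation}
It remains to prove $w(k)\le C\log^2(2+k)$.

Return to the special case, with $k\ge1$ and with $\alpha$ of law $\mu$. Make the
plain restriction to a $\frac12$-sample $A$. For $\theta=(A,y)$, the multi-index
$\alpha_A$ and the polynomials $f(\cdot,y)$, the function $\ell$ becomes
$\ell'=\log(\mu(\alpha_A)/\|f_{\alpha_A}\|_2^2)$. Direct summation gives
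$\E\e^{\ell'-\ell}\le1$, so $\E(\ell'-\ell)_+\le1$. By \eqref{eq:plain} and
\eqref{eq:conditioning},
\[
 \E\sum_{v\in S}(\xi_v(\alpha)-\ell)_+
 =2\E\sum_{v\in S\cap A}(\xi_v(\alpha)-\ell)_+
 \le2\E\bigl[|\alpha_A|\,w(|S\cap A|)\bigr]+Cm\log(2+k).
\]
Expanding $|\alpha_A|=\sum_v\alpha_v\one_{v\in A}$, we find
\[
 w(k)\le\E\,w\bigl(1+\Bin(k-1,\tfrac12)\bigr)+C\log(2+k).
\]
Iterate this $r$ times and then use $w(k')\le Ck'$. The result is
$w(k)\le C(1+k2^{-r})+Cr\log(2+k)$. Take $r=\lceil\log_2k\rceil$.
\end{proof}

The next lemma shows that very large surprisals can be discarded.

\begin{lemma}\label{lem:tail}
Let $f$ be $m$-homogeneous with $m\ge1$ and $\|f\|_\infty\le1$. If the law $\mu$
of $\alpha$ satisfies $\mu(\alpha)\le\e^h|a_\alpha|^2$, then
\[
 \E\sum_{v\in S}\bigl(\xi_v(\alpha)-h-Cm^{3/5}\bigr)_+\le Cm.
\]
\end{lemma}

\begin{proof}
Put $k=\lceil m^{2/5}\rceil$ and $\sigma(T)=-\log\Pp(T\subset S)$. Since
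$\Pp(T\subset S)\le\e^h\pi_T$, inequality \eqref{eq:taylor} gives
\[
 \E\sum_{T\subset S,\,|T|=j}\e^{\sigma(T)/(j+1)}\le\e^{(jh+Cm)/(j+1)}
 \qquad(1\le j\le k).
\]
We use Markov's inequality, a union bound over $j$, and $(k+1)\log k\le Cm$. They
show that, outside an event of probability $\e^{-x/(k+1)}$, every $T\subset S$
with $|T|\le k$ has $\sigma(T)\le|T|h+Cm+x$.

Successive conditioning gives
$\E[\one_{T\subset S}\prod_{v\in T}\e^{\xi_v}]\le1$ for each $T$. Therefore
\[
 \E\sum_{T\subset S}\exp\Bigl(\sum_{v\in T}\xi_v-\sigma(T)\Bigr)
 \le\sum_T\Pp(T\subset S)\le2^m.
\]
Outside an event of probability $\e^{-x}$, every $T\subset S$ thus has
$\sum_{v\in T}\xi_v\le\sigma(T)+m+x$.

Let $Z\ge0$ be the maximum of $\sum_{v\in T}(\xi_v-h)$ over $T\subset S$ with
$|T|\le k$. The two tail bounds give $\E(Z-C_1m)_+\le k+2$ for an absolute $C_1$.
Apart from the $k$ largest, all the numbers $\xi_v-h$ with $v\in S$ are at most
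$Z/k$. Hence
\[
 \sum_{v\in S}\Bigl(\xi_v-h-\frac{C_1m}k\Bigr)_+\le Z+\frac mk(Z-C_1m)_+,
\]
and we take expectations.
\end{proof}

\subsection{Sampling under a change of measure}

\begin{lemma}\label{lem:coins}
Let $(\mathcal F_v)_{v=0}^n$ be a filtration. Let $\chi_v\in\{0,1\}$ be
$\mathcal F_v$-measurable, and let $w_v\in[0,B]$ be
$\mathcal F_{v-1}$-measurable. Suppose that
$Q(\chi_v=1\mid\mathcal F_{v-1})=p$ on $\{w_v\ne0\}$. Then, for every law $P$ and
$0<\varepsilon\le1$,
\[
 \Bigl|\E_P\sum_v(\chi_v-p)w_v\Bigr|
 \le\varepsilon p\,\E_P\sum_vw_v+\frac B\varepsilon\KL(P\|Q).
\]
\end{lemma}

\begin{proof}
For $|x|\le1$ we have $1+p(\e^x-1)\le\exp(px+px^2)$. Take
$x=\pm\varepsilon w_v/B$ and condition successively. This shows that
$\Phi=\frac\varepsilon B\sum_v(\pm(\chi_v-p)-\varepsilon p)w_v$ satisfies
$\E_Q\e^\Phi\le1$. Apply \eqref{eq:DV}.
\end{proof}

\section{A transport inequality for spread polynomials}\label{sec:transport}

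In this section $m\ge1$, and $g$ and $G=\sum c_\alpha z^\alpha$ are nonzero
polynomials of degree at most $m$ with
\[
 \|g\|_\infty\le1,\qquad\|G\|_2=1.
\]
Put $\tilde g=g/\|g\|_2$. Let $\nu$ be a probability measure on the torus whose
density $\rho$ satisfies
\begin{equation}\label{eq:rho}
 \rho\le\e^\kappa|\tilde gG|
\end{equation}
for some $\kappa\ge0$. Taking logarithms and then using \eqref{eq:L4}, we get
\begin{equation}\label{eq:kappa}
 \KL\bigl(\nu\,\big\|\,|\tilde g|^2\bigr)+\KL\bigl(\nu\,\big\|\,|G|^2\bigr)
 \le2\kappa,
 \qquad
 \KL(\nu)\le4\kappa+2m.
\end{equation}
We now show that variables which are rare in $G$ can contribute much less than
$m$ to this entropy.

\begin{proposition}\label{prop:transport}
Split the coordinates into two sets $V$ and $U$. Let $t\ge0$, let $\Lambda$
exceed a sufficiently large absolute constant, and suppose that
\begin{equation}\label{eq:spread}
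 \sum_{\alpha:\,T\subset S(\alpha)}|c_\alpha|^2\le\e^{t-\Lambda|T|}
 \qquad(T\subset U).
\end{equation}
If $z$ has law $\nu$, then
\[
 \cI:=\E\KL\bigl(\law(z_U\mid z_V)\bigr)
 \le C\Bigl(\kappa+\frac{\log(1/\|g\|_2)}\Lambda+\frac{m+t}{\sqrt\Lambda}\Bigr).
\]
\end{proposition}

\begin{proof}
In this proof we order the coordinates so that $V$ comes first. Let $\rho_v$ be
the conditional density of $z_v$ given $z_{<v}$, with $\rho_v\equiv1$ where the
density of $z_{<v}$ vanishes. Put $k_v=\int\rho_v\log\rho_v$, a function of
$z_{<v}$. Then
\[
 K:=\KL(\nu)=\E\sum_vk_v,
 \qquad
 \cI=\E\sum_{v\in U}k_v\le4\kappa+2m.
\]
Divide $U$ into three random sets $U_1,U_2,U_3$ according as
\[
 k_v\le\e^{-\Lambda/16},\qquad
 \e^{-\Lambda/16}<k_v\le\e^{-\sqrt\Lambda},\qquad
 k_v>\e^{-\sqrt\Lambda}.
\]
The class of $v$ is determined by $z_{<v}$. Put $\cI_i=\E\sum_{v\in U_i}k_v$, and
note that
\begin{equation}\label{eq:counts}
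 \E|U_2|\le\e^{\Lambda/16}\cI,
 \qquad
 \E|U_3|\le\e^{\sqrt\Lambda}\cI\le\e^{\Lambda/16}\cI.
\end{equation}
By \eqref{eq:kappa},
\begin{equation}\label{eq:start}
 \E\log|\Phi(z)|^2-K\ge-2\kappa\qquad\text{for }\Phi\in\{\tilde g,G\}.
\end{equation}

\smallskip\noindent
\emph{Step 1: moving one class of coordinates.}
Write $z_v=\e^{2\pi\mathrm ix_v}$ with $0\le x_v<1$. Let
$F_v(x)=\int_0^x\rho_v$ and $\delta_v=F_v(x_v)-x_v$. Pinsker's inequality gives
$|\delta_v|\le\sqrt{k_v}$. Fix $i\in\{1,2\}$, and for $\zeta\in\C$ define
\[
 z(\zeta)_v=z_v\exp\bigl(2\pi\mathrm i\,\zeta\,\delta_v\one_{v\in U_i}\bigr).
\]
Let $0\le\zeta<1$, fix $z_{<v}$, and suppose that $v\in U_i$. The increasing
bijection $x\mapsto(1-\zeta)x+\zeta F_v(x)$ of $[0,1]$ sends $\rho_v$ to a density
whose value at the image of $x$ is
\[
 \frac{\rho_v(x)}{1-\zeta+\zeta\rho_v(x)}\le\rho_v(x)^{1-\zeta}.
\]
So the conditional law of $z(\zeta)_v$ has relative entropy at most
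$(1-\zeta)k_v$. This also holds for $\zeta=1$, when that law is uniform. Since
$z(\zeta)_{<v}$ is a function of $z_{<v}$, the chain rule and convexity give
$\KL(\law z(\zeta))\le K-\zeta\cI_i$. For $\Phi\in\{\tilde g,G\}$, inequality
\eqref{eq:DV} now yields
\[
 u(\zeta):=\E\log|\Phi(z(\zeta))|^2-K\le-\zeta\cI_i\qquad(0\le\zeta\le1).
\]

For large $R$, consider harmonic measure at $0$ in the domain
$\{|\zeta|<R\}\setminus[\frac12,1]$. The outer circle has measure
$\eta\le C/\log R\le\frac12$. Indeed, the Green function of
$\C\setminus[\frac12,1]$ with pole at infinity vanishes on the segment and is at
least $\log R-C$ on the circle. For each $z$, the subharmonic function
$\log|\Phi(z(\zeta))|$ is bounded at $0$ by its integral against this harmonic
measure. Take expectations and use \eqref{eq:start}. If $\Gamma\ge0$ and
$u\le\Gamma$ on $|\zeta|=R$, we get
$-2\kappa\le-(1-\eta)\cI_i/2+\eta\Gamma$. Thus
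\begin{equation}\label{eq:two-constants}
 \cI_i\le8\kappa+\frac{C\Gamma}{\log R}.
\end{equation}

\smallskip\noindent
\emph{Step 2: the first class.}
Take $i=1$, $\Phi=\tilde g$ and $R=\e^{\Lambda/32}$. On $|\zeta|=R$ every
coordinate of $z(\zeta)$ has modulus at most $\e^{2\pi}$. A polynomial of degree
at most $m$ that is bounded by $1$ on the unit polydisc is bounded by
$\e^{2\pi m}$ at such points. We may therefore take
$\Gamma=4\pi m+2\log(1/\|g\|_2)$, and
\begin{equation}\label{eq:I1}
 \cI_1\le8\kappa+C\,\frac{m+\log(1/\|g\|_2)}\Lambda.
\end{equation}

\smallskip\noindent
\emph{Step 3: the growth of $G$ in few coordinates, and the second class.}
For a multi-index $\gamma$ with support $T\subset U$, let $G_\gamma$ be the sum of
the terms $c_\alpha z^\alpha$ with $\alpha_T=\gamma$. In particular $G_0=G$. Then
$\|G_\gamma\|_2^2\le\e^{t-\Lambda|T|}$ and $\sum_\gamma\|G_\gamma\|_2^2\le2^m$.
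By \eqref{eq:L4}, the function
$\mathcal M=\max_\gamma\e^{\Lambda|S(\gamma)|/4}|G_\gamma|$ satisfies
\[
 \int\mathcal M^4\le4^m\sum_\gamma\e^{\Lambda|S(\gamma)|}\|G_\gamma\|_2^4
 \le8^m\e^t.
\]
Hence $\E\log\mathcal M(z)^2-K\le t+2m$ by \eqref{eq:DV}.

Let $U'\subset U$, and let $b_{v,j}$ be complex numbers with
$|b_{v,j}|\le\e^{\Lambda/16+2\pi j}$. Writing $b=1+(b-1)$ and expanding gives
\begin{equation}\label{eq:multiplier}
 \sum_\alpha c_\alpha z^\alpha\prod_{v\in U'\cap S(\alpha)}b_{v,\alpha_v}
 =\sum_{\gamma:\,S(\gamma)\subset U'}G_\gamma(z)
   \prod_{v\in S(\gamma)}(b_{v,\gamma_v}-1).
\end{equation}
At most $2^m$ multi-indices of degree at most $m$ have a given support. The
modulus of \eqref{eq:multiplier} is therefore at most
\[
 \mathcal M_{U'}(z):=\mathcal M(z)\,2^m\e^{2\pi m}
 \bigl(1+2\e^{-3\Lambda/16}\bigr)^{|U'|}.
\]
This bound is pointwise, so $U'$ and the $b_{v,j}$ may depend on $z$. By
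\eqref{eq:counts},
\begin{equation}\label{eq:Gamma}
 \E\log\mathcal M_{U_i}(z)^2-K\le\Gamma_0:=C(t+m+\kappa)\qquad(i=2,3).
\end{equation}

Apply Step~1 with $i=2$, $\Phi=G$ and $R=\e^{\sqrt\Lambda/2}$. On $|\zeta|=R$, the
value $G(z(\zeta))$ has the form \eqref{eq:multiplier} with $U'=U_2$ and
$|b_{v,j}|=|\e^{2\pi\mathrm ij\zeta\delta_v}|\le\e^{2\pi j}$. Thus
\begin{equation}\label{eq:I2}
 \cI_2\le8\kappa+C\Gamma_0/\sqrt\Lambda.
\end{equation}

\smallskip\noindent
\emph{Step 4: the third class.}
Obtain $z^*$ from $z$ by replacing the coordinates in $U_3(z)$ by independent
uniform ones, and put $\mathcal N(z)=\E[|G(z^*)|^2\mid z]$. The function
$\tilde\rho=\prod_{v\in U_3}\rho_v$ is a probability density, as one sees by
integrating the coordinates in reverse order. If $z$ is drawn from $\tilde\rho$,
then each $z_v^*$ is uniform given $(z_{<v},z^*_{<v})$, so $z^*$ has Haar law.
Hence $\int\mathcal N\tilde\rho=1$. Under $\nu$ we have
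$\E\log\tilde\rho=\cI_3$. Jensen's inequality, applied to
$\mathcal N\tilde\rho/\rho$, gives
\[
 \E\log\mathcal N(z)-K\le-\cI_3.
\]

Consider the polynomial
$\phi_z(\zeta)=\sum_\alpha c_\alpha z^\alpha\zeta^{|S(\alpha)\cap U_3|}$, for which
$\phi_z(1)=G(z)$. Let $|\zeta|=\e^{-\sqrt\Lambda}$. Group the terms according to
$\gamma=\alpha_{U_3}$. Cauchy--Schwarz and Parseval give
\[
 |\phi_z(\zeta)|^2
 \le\mathcal N(z)\sum_{S(\gamma)\subset U_3,\ |\gamma|\le m}|\zeta|^{2|S(\gamma)|}
 \le\mathcal N(z)\,\e^{m/\Lambda}\bigl(1+\Lambda\e^{-2\sqrt\Lambda}\bigr)^{|U_3|}.
\]
In the last step we inserted the factor $\e^{(m-|\gamma|)/\Lambda}\ge1$ and used
$\sum_{j\ge1}\e^{-j/\Lambda}\le\Lambda$. On $|\zeta|=\e^{\Lambda/16}$ we have
$|\phi_z(\zeta)|\le\mathcal M_{U_3}(z)$ by Step~3. Apply the three-circles theorem
at $\zeta=1$, where the outer circle has weight $\eta\le16/\sqrt\Lambda$. Taking
expectations and using \eqref{eq:counts}, \eqref{eq:start} and \eqref{eq:Gamma},
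we obtain
\[
 -2\kappa\le(1-\eta)\Bigl(-\cI_3+\frac m\Lambda+\Lambda\e^{-\sqrt\Lambda}\cI\Bigr)
 +\eta\Gamma_0.
\]
Since $\cI\le4\kappa+2m$, it follows that
$\cI_3\le4\kappa+C\Gamma_0/\sqrt\Lambda$. Adding \eqref{eq:I1} and \eqref{eq:I2}
completes the proof.
\end{proof}

\section{Degree reduction by an unbounded factor}\label{sec:step}

Fix an integer $M$ larger than a suitable absolute constant, and put
\begin{equation}\label{eq:parameters}
 \Lambda_*=\Bigl\lceil\frac{\log M}{\log\log M}\Bigr\rceil,\qquad
 L=\lfloor\Lambda_*^{1/6}\rfloor,\qquad
 s=\frac1L,\qquad
 J=\lceil4\log M\rceil.
\end{equation}

\subsection{States and reductions}

A \emph{state} is a triple $(f,\mu,\Lambda)$. Here $f$ is an $m$-homogeneous
polynomial with $0\le m\le M$ and $\|f\|_\infty\le1$, the law $\mu$ is carried by
the exponents $\alpha$ with $a_\alpha\ne0$, and the \emph{level} $\Lambda$ is an
integer with $\Lambda\ge\Lambda_*$. With $\alpha\sim\mu$ and an independent
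$s$-sample $A$, define
\begin{gather*}
 h=\max_{\mu(\alpha)>0}\log\frac{\mu(\alpha)}{|a_\alpha|^2},\qquad
 H=H(\alpha),\qquad
 \Psi=\E\sum_{v\in S}\bigl(\xi_v(\alpha)-\Lambda\bigr)_+,\\
 \Delta=\frac1sH(\alpha_A\mid A)-H,\qquad
 \cE=\frac{(m\Lambda-H)_+}{\log^6M}.
\end{gather*}
We have $h\ge0$ by Parseval and $\Delta\ge0$ by \eqref{eq:sample}. By
\eqref{eq:H-xi},
\begin{equation}\label{eq:H-Psi}
 H\le\Psi+\Lambda\E|S|+2m.
\end{equation}
The quantity we want to preserve is $\Psi$. The state is \emph{regular} if
$m\ge\log^{30}M$ and $h\le\Lambda+\log^2M$.

A \emph{reduction} of the state has three stages.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item Independently of $\alpha$ and of the other coordinates, put each coordinate
in $A$, in $A'$, or in neither, with probabilities $s$, $s$ and $1-2s$. Write
\[
 R=A\cup A',\qquad \cR=(A,A',\alpha_R),\qquad g=f_{\alpha_R}.
\]
\item As functions of $\cR$, choose an integer $j\in[0,J]$ and a probability
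density $\rho$ on $\T^{R^c}$ such that
\begin{equation}\label{eq:admissible}
 \mu(\alpha_R)\,\rho\le4\e^{h+j}|g|^2.
\end{equation}
Draw $z\in\T^{R^c}$ from $\rho$.
\item Put $m'=|\alpha_A|$ and $m''=|\alpha_{A'}|$. Draw $z'\in\T^{A'}$ with density
proportional to the squared modulus of the $m''$-homogeneous part of
$z'\mapsto f_{\alpha_A}(z',z)$.
\end{enumerate}
The \emph{outcome} is $\omega=(A,A',z,z',j,m',m'')$. Take the part of $f$ of degree
$m'$ in $A$ and degree $m''$ in $A'$, and fix the variables outside $A$ at $(z',z)$.
Call the resulting polynomial $f_\omega$, and let
$\mu_\omega=\law(\alpha_A\mid\omega)$.

Sum \eqref{eq:admissible} over the $\alpha_{A'}$ of degree $m''$ that lead to a
given $j$, and apply Parseval in $z'$. This shows that, given $(A,A')$,
\begin{equation}\label{eq:density}
 \text{the density of }(z,z',j,m',m'',\alpha_A)\text{ is at most }
 4\e^{h+j}|a_{\alpha_A}(f_\omega)|^2,
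\end{equation}
with counting measure on the discrete variables. The new state is
$(f_\omega,\mu_\omega,\Lambda+2j)$. We mark its quantities with the index $\omega$.

\begin{proposition}\label{prop:step}
Every regular state has a reduction for which
\begin{align}
 \frac1s\E H_\omega&\ge H+\Delta-CLm-\cE,\label{eq:step-H}\\
 \frac1s\E\Psi_\omega&\ge\Bigl(1-\frac C{\Lambda_*}\Bigr)\Psi
   +\frac1s\E\bigl[j|S\cap A|\bigr]-Cs\Delta-Cm-\cE.\label{eq:step-Psi}
\end{align}
For a state that is not regular, the same holds with $CLm$ in place of $Cm$ in
\eqref{eq:step-Psi}.
\end{proposition}

The gain over the plain restriction is the term $Cm$ in \eqref{eq:step-Psi}. The
loss $Cs\Delta$ will be controlled through the gain $\Delta$ in
\eqref{eq:step-H}.

\subsection{Proof of the reduction estimate}

If the state is not regular, take $j=0$ and $\rho=|g|^2/\|g\|_2^2$. Then
$I(\alpha_A;\omega\mid A)\le Cm$ by \eqref{eq:L4}, and both assertions follow from
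Lemma~\ref{lem:surprisal}.

From now on the state is regular. Put
\[
 B=m^{2/3},\qquad\varepsilon=1/\Lambda_*,\qquad
 \psi(x)=\min\{(x-\Lambda)_+,B\}.
\]
We often use $\psi(x)\le\psi(x')+(x-x')_+$. By regularity
$\Lambda+B\ge h+Cm^{3/5}$, so Lemma~\ref{lem:tail} gives
\begin{equation}\label{eq:truncate}
 \E\sum_{v\in S}\psi(\xi_v(\alpha))\ge\Psi-Cm.
\end{equation}

\smallskip\noindent
\emph{Step 1: pinning the exponents in $A$.}
Let $W=(A,\alpha_A)$, and let $\mu_v$ be the law of $\alpha_v$ given $W$. Divide
$A^c$ into frequent and rare coordinates:
\[
 V=\{v\notin A:\Pp(v\in S\mid W)>\e^{-\Lambda}\},\qquad U=A^c\setminus V.
\]
For $v\in U$ let $\eta_v=\xi_v(\alpha_U\mid W)$, and define
\[
 Y=Y(W,\alpha_U)=\sum_{v\in S\cap U}\psi(\eta_v),
 \qquad
 \tau=\log\frac{\mu(\alpha\mid W)}{\prod_{v\notin A}\mu_v(\alpha_v)}.
\]
We claim that
\begin{equation}\label{eq:pinning}
 \E\tau_+\le\Delta+1,\qquad \E Y\ge(1-s)\Psi-s\Delta-Cm.
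\end{equation}

Let $e_v$ be the entropy of $\alpha_v$ given the parts of $A$ and $\alpha_A$ before
$v$. The event $v\in A$ is independent of these data and of $\alpha$. Hence
$H(\alpha_A\mid A)=s\sum_ve_v$, that is, $\sum_ve_v=H+\Delta$. Also
$H(\alpha\mid W)=H-s(H+\Delta)$. Since conditioning lowers entropy,
\[
 \E\tau\le(1-s)\sum_ve_v-H(\alpha\mid W)=\Delta.
\]
Together with $\E\e^{-\tau}\le1$, this proves the first claim.

For fixed $A$, the sum of $I(\alpha_v;\alpha_A\mid\alpha_{<v})$ over $v\notin A$
equals $\sum_{v\notin A}H(\alpha_v\mid\alpha_{<v})-H(\alpha\mid\alpha_A)$. Its mean
is $(1-s)H-H(\alpha\mid W)=s\Delta$. The second inequality in \eqref{eq:two}
therefore gives
\[
 \E\sum_{v\in S\setminus A}\bigl(\xi_v(\alpha)-\xi_v(\alpha\mid W)\bigr)_+
 \le s\Delta+m.
\]
By the first inequality in \eqref{eq:two}, at a further total cost $m$ we can
replace $\xi_v(\alpha\mid W)$ by $\eta_v$ for $v\in U$, and by
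$-\log\Pp(v\in S\mid W)$ for $v\in V$. The latter number is below $\Lambda$, where
$\psi$ vanishes. Now \eqref{eq:truncate} gives the second claim.

\smallskip\noindent
\emph{Step 2: the dual polynomial and the choice of $j$ and $\rho$.}
Put $\lambda=\min\{L^2,\lfloor s\tau_+/m\rfloor+1\}$. Consider integer triples
$b=(r,l,j)$ with $0\le r\le Bm$, $1\le l\le L^2$ and $0\le j\le J$. There are at
most $M^3$ of them. Call $b$ \emph{feasible} for $\cR$ if
\[
 p_b:=\Pp(Y\ge r,\ \lambda=l\mid\cR)\ge\e^{-j}.
\]
Some triple $(0,l,J)$ is feasible. Choose a feasible $b=(r,l,j)$ that maximizes
\[
 \sigma:=r-ml-8mj.
\]
This defines $j$ as a function of $\cR$. For integers $1\le l'\le L^2$ and
$0\le i\le3\log M$, maximality implies
\[
 \Pp\bigl(\lambda=l',\ Y\ge\sigma+1+9ml'+8mi\mid\cR\bigr)<\e^{-l'-i}.
\]
Otherwise a triple with last entries $l'$ and $l'+i$ would be feasible and have a
larger score. So the variable $Y-9m\lambda-\sigma-1$ is at least $8mi$ with
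probability at most $\e^{-i}$. It never exceeds $M^2$, hence its mean is at most
$Cm$. By \eqref{eq:pinning},
\begin{equation}\label{eq:score}
 \E\sigma\ge(1-s)\Psi-Cs\Delta-Cm.
\end{equation}

For each value of $W$ and each triple $b$, define a polynomial in the variables of
$A^c$ by
\[
 F=F^{W,b}=\sum_\alpha\sqrt{\mu(\alpha\mid W)}\,
 \frac{a_\alpha}{|a_\alpha|}\,z^{\alpha_{A^c}}.
\]
The sum runs over the exponents of positive conditional probability with $Y\ge r$
and $\lambda=l$. Then $\|F\|_2\le1$. Once $(W,b)$ is fixed, $F$ does not depend on
$A'$.

For the chosen $b$, let $F_{\alpha_{A'}}$ be the coefficient of
$z^{\alpha_{A'}}$ in the expansion of $F$ in the variables of $A'$. Its squared
$L^2$ norm is $\mu(\alpha_{A'}\mid W)p_b$. Put
\[
 G=\frac{F_{\alpha_{A'}}}{\|F_{\alpha_{A'}}\|_2},\qquad Z=\int|gG|.
\]
The coefficients of $G$ have the same arguments as those of $g$, and their squared
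moduli are $\mu(\alpha)/(\mu(\alpha_R)p_b)$. Since
$|a_\alpha|^2\ge\e^{-h}\mu(\alpha)$,
\begin{equation}\label{eq:Z}
 Z^2\ge|\langle g,G\rangle|^2\ge\e^{-h}\mu(\alpha_R)p_b\ge\e^{-h-j}\mu(\alpha_R).
\end{equation}
Let $\rho$ be the probability density proportional to $|gG|$ on the set
$\{|g|\ge Z|G|/2\}$, and zero elsewhere. The complement of this set contributes at
most $Z/2$ to $\int|gG|$. Hence $\rho\le2|gG|/Z$ and $\rho\le4|g|^2/Z^2$. The
second bound and \eqref{eq:Z} give \eqref{eq:admissible}. The first gives
\eqref{eq:rho} with $\kappa=\log(2\|g\|_2/Z)$. The reduction is now defined.

\smallskip\noindent
\emph{Step 3: the size of $\kappa$.}
Put $\delta=\log(\e^h\|g\|_2^2/\mu(\alpha_R))\ge0$. By \eqref{eq:Z},
$2\kappa\le\log4+J+\delta$. We also have $\kappa\le M^2$. To see this, apply the
Paley--Zygmund inequality to $|g|^p$ with $p=1/(10m)$. By \eqref{eq:hyper},
\[
 |g|\ge10^{-10m}\|g\|_p\ge10^{-10m}(20m)^{-m/2}\|g\|_2
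\]
on a set of measure at least $0.81\cdot2^{-1/10}>3/4$. The same holds for $G$, and
so $\kappa\le Cm\log(2m)\le M^2$.

To estimate $\delta$, consider for a moment the plain restriction to the
$2s$-sample $R$, and put $u=|S\cap R|$. For that restriction the function $\ell$ of
Lemma~\ref{lem:rough} equals $h-\delta$. By \eqref{eq:sample}, \eqref{eq:plain},
\eqref{eq:H-xi} and that lemma,
\[
 2sH-2m\le H(\alpha_R\mid R,y)\le\E[u(h-\delta)]+Cm\log^2M.
\]
Since $\E u=2s\E|S|$, this can be written as
\[
 \E[u\delta]+2sh\,\E(m-|S|)\le2s(mh-H)+Cm\log^2M.
\]
Separating the cases $u\ge sm/2$ and $|S|\le m/2$ from the remaining one, we have
\[
 \min\{\delta,2M^2\}\le\frac{2u\delta}{sm}+\frac{2h(m-|S|)}m+(\delta-h)_+
 +2M^2\one_{\{|S|>m/2,\ u<sm/2\}}.
\]
Here $\E(\delta-h)_+\le\E\e^{\delta-h}\le\|f\|_2^2\le1$. The last event has
probability at most $\e^{-sm/8}\le M^{-2}$ by Chernoff's bound. Therefore
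\[
 K_0:=2\E\kappa+8\log M\le C(\Lambda-H/m)_++C\log^3M.
\]
By regularity $B/(\varepsilon s)\le m/\log^8M$. It follows that
\begin{equation}\label{eq:K0}
 \frac{BK_0}{\varepsilon s}\le\frac{m+\cE}{\log M}.
\end{equation}

By \eqref{eq:L4}, $z'$ has conditional relative entropy at most $2m''$, whose mean
is $2sm$. Thus
\begin{equation}\label{eq:last-stage}
 I(\alpha_A;\omega\mid A,A',z)\le2sm+3\log(M+1)\le3sm.
\end{equation}
By \eqref{eq:kappa}, $I(\alpha_A;z\mid A,A')\le2K_0+2m$. These two bounds and
\eqref{eq:K0} prove \eqref{eq:step-H}.

\smallskip\noindent
\emph{Step 4: the rare coordinates.}
Write $z_U$ and $z_V$ for the parts of $z$ indexed by $U\setminus A'$ and
$V\setminus A'$, and put
\[
 \cI=\E\KL\bigl(\law(z_U\mid\cR,z_V)\bigr).
\]
If $l<L^2$, every exponent occurring in $F$ satisfies
$\mu(\alpha\mid W)\le\e^{lm/s}\prod_{v\notin A}\mu_v(\alpha_v)$. Sum this over the
exponents with the given $\alpha_R$ whose support contains a set
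$T\subset U\setminus A'$. We find that $G$ satisfies \eqref{eq:spread} with
\[
 t=\frac{lm}s+j+\log_+\frac{\prod_{v\in A'}\mu_v(\alpha_v)}{\mu(\alpha_{A'}\mid W)}.
\]
The last term has mean at most $1$. In this case we apply
Proposition~\ref{prop:transport} and use $\Lambda^{-1/2}\le s^3$. If $l=L^2$, we use
instead the bound $4\kappa+2m=4\kappa+2s^2ml$ from \eqref{eq:kappa}. Next,
$\delta\ge0$ gives
\[
 \E\log\|g\|_2^{-2}\le h+H(\alpha_R\mid A,A')\le h+2s(H+\Delta).
\]
We have $h/\Lambda\le sm$ by regularity, and $H/\Lambda\le3m+\varepsilon\Psi$ by
\eqref{eq:H-Psi}. Since $\varepsilon\le s$, these estimates combine to
\begin{equation}\label{eq:rare}
 \frac{\cI}s\le C\Bigl(\frac{K_0}s+m+\varepsilon\Psi+s\Delta+sm\,\E l\Bigr).
\end{equation}

\smallskip\noindent
\emph{Step 5: the frequent coordinates.}
The point $z_V$ may carry information of order $m$. We show that only a fraction
$O(s)$ of it affects the rare coordinates in $A'$. For this we extend the
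experiment so that all rare exponents and all frequent variables are present at
once.

Define a reference law $Q$ as follows. The variable $W$ has its actual law. Given
$W$, the triple $b$ is uniform among those with $F=F^{W,b}\ne0$. Given $(W,b)$,
expand $F=\sum_\gamma F_\gamma(x)z^\gamma$ in the variables of $U$, with
$x\in\T^V$. Draw $(\gamma,x)$ with density $|F_\gamma(x)|^2/\|F\|_2^2$.
Independently, let $A'$ be an $s'$-sample of $A^c$, where $s'=s/(1-s)$.

We compare the actual variable
\[
 X=(W,b,A',\alpha_{A'\cap U},z_V)
\]
with the variable $(W,b,A',\gamma_{A'},x_{V\setminus A'})$ under $Q$. By Parseval,
the latter has the same law as the variable $X$ obtained by taking $(W,b,A')$ from
$Q$ and then drawing $(\alpha_{A'},z)$ with density
$|F_{\alpha_{A'}}(z)|^2/\|F\|_2^2$. Relative to this last experiment, the actual
law of $(W,b,A',\alpha_{A'},z)$ has density at most
$M^3\e^J\|F\|_2^2\,\rho/|G|^2$.

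Enlarge the actual probability space by drawing $(\gamma,x)$ from its
$Q$-conditional law given $(W,b,A',\gamma_{A'},x_{V\setminus A'})=X$. Do this
independently of everything else given $X$. Let $P$ be the resulting law of
$(W,b,A',\gamma,x)$. The density bound just found, data processing and
\eqref{eq:kappa} give
\begin{equation}\label{eq:PQ}
 \KL(P\|Q)+\E\log\|F\|_2^{-2}\le3\log M+J+2\E\kappa\le K_0.
\end{equation}
Both terms on the left are nonnegative. In particular $P\ll Q$, so
$Y(W,\gamma)\ge r$ and $|\gamma|\le m$ almost surely. By construction
$\gamma_{A'}=\alpha_{A'\cap U}$ and $x_{V\setminus A'}=z_V$.

Let $Q_0$ be defined like $Q$, except that $\gamma$ has the law of $\alpha_U$ given
$W$, and $x$ is independent with Haar law. Since
$\|F_\gamma\|_2^2\le\Pp(\alpha_U=\gamma\mid W)$,
\[
 \frac{dQ}{dQ_0}\le\frac1{\|F\|_2^2}\cdot\frac{|F_\gamma(x)|^2}{\|F_\gamma\|_2^2}.
\]
The last factor has $Q$-mean at most $4^m$ by \eqref{eq:L4}. Hence \eqref{eq:DV} and
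\eqref{eq:PQ} give $\KL(P\|Q_0)\le2K_0+2m$.

Put $\theta=(W,b,x)$ and $\zeta_v=\xi_v(\gamma\mid\theta)$, computed under $P$. The
corresponding surprisals under $Q_0$ are the $\eta_v$, evaluated at $\gamma$. The
second inequality in \eqref{eq:two}, the chain rule and $Y(W,\gamma)\ge r$ show that
\[
 \E\sum_{v\in S(\gamma)}\psi(\zeta_v)\ge\E r-2K_0-3m.
\]
The weights $\one_{v\in S(\gamma)}\psi(\zeta_v)$ are functions of $(\theta,\gamma)$.
Under $Q$, given $(\theta,\gamma)$, the set $A'$ is an $s'$-sample of $A^c$. By
Lemma~\ref{lem:coins},
\begin{equation}\label{eq:share}
 \E\sum_{v\in S(\gamma)\cap A'}\psi(\zeta_v)
 \ge(1-\varepsilon)s'\E r-Csm-CBK_0/\varepsilon.
\end{equation}

Now reveal $A'$ and $z_U$, and put $\zeta_v^*=\xi_v(\gamma\mid\theta,A',z_U)$. We
have $I(\gamma;A'\mid\theta)\le\KL(P\|Q)\le K_0$. The law of $z_U$ given
$(\theta,A',\gamma)$ equals its law given $X$, and $X$ is a function of
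$(\cR,z_V)$. By convexity, $I(\gamma;z_U\mid\theta,A')\le\cI$. Apply the second
inequality in \eqref{eq:two} on the event $v\in A'$, and sum over $v$. This gives
\begin{equation}\label{eq:reveal}
 \E\sum_{v\in S(\gamma)\cap A'}(\zeta_v-\zeta_v^*)_+\le K_0+\cI+sm.
\end{equation}

\smallskip\noindent
\emph{Step 6: passing from $A'$ to $A$.}
Write $\chi_v=\one_{v\in A}$, and define
\[
 \cG_v=\bigl(R,z,\chi_{<v},(\alpha_A)_{<v}\bigr),\qquad
 \xi_v^\circ=-\log\Pp(v\in S\cap R\mid\cG_v),\qquad
 w_v=\one_{v\in S\cap R}\,\psi(\xi_v^\circ).
\]
The data $\cG_v$ are determined by $(\theta,A',z_U)$. The first inequality in
\eqref{eq:two} therefore gives
$\E\sum_{v\in S(\gamma)\cap A'}(\zeta_v^*-\xi_v^\circ)_+\le\E|S\cap R|\le2sm$.
Since $S(\gamma)\cap A'\subset S$, it follows from \eqref{eq:share} and
\eqref{eq:reveal} that
\begin{equation}\label{eq:Aprime}
 \E\sum_{v\in A'}w_v\ge(1-\varepsilon)s'\E r-\cI-Csm-CBK_0/\varepsilon.
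\end{equation}

Let $Q_1$ be the law that $(\cR,z)$ would have if $z$ were drawn from
$|g|^2/\|g\|_2^2$. By \eqref{eq:kappa}, the actual law has relative entropy at most
$K_0$ with respect to $Q_1$. The polynomial $g$ depends only on $(R,\alpha_R)$.
Thus under $Q_1$, given $(R,\alpha_R,z)$, the $\chi_v$ with $v\in R$ are independent
fair coins. The weight $w_v$ is a function of $(R,\alpha_R,z,\chi_{<v})$.
Lemma~\ref{lem:coins} with $p=\frac12$ yields
\begin{equation}\label{eq:swap}
 \E\sum_{v\in A}w_v\ge(1-2\varepsilon)\E\sum_{v\in A'}w_v-2BK_0/\varepsilon.
\end{equation}

It remains to compare $\xi_v^\circ$ with $\xi_v(\alpha_A\mid\omega)$. Put
$I_v=I(A;\alpha_R\mid\cG_v)$. For the first coordinate, the comparison with $Q_1$
gives $I_v\le K_0$. The next datum $\cG_{v+1}$ is obtained from $\cG_v$ by revealing
$\chi_v$ and then $\chi_v\alpha_v$. By the chain rule,
\begin{align*}
 I_v-I_{v+1}
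 &=I(\chi_v;\alpha_R\mid\cG_v)+I(A;\chi_v\alpha_v\mid\cG_v,\chi_v)\\
 &\ge\E\Bigl[\chi_v\KL\bigl(\law(\alpha_v\mid\cG_v,A)\,\big\|\,
   \law(\alpha_v\mid\cG_v)\bigr)\Bigr].
\end{align*}
For the inequality, insert the intermediate law
$\law(\alpha_v\mid\cG_v,\chi_v)$ in the last line. One of the two resulting terms
equals the second mutual information, and the other is at most the first. For
$v\in A$ we have $\xi_v(\alpha_A\mid A,A',z)=-\log\Pp(v\in S\mid\cG_v,A)$. Sum over
$v$ and use \eqref{eq:two}, and then use \eqref{eq:learn} and
\eqref{eq:last-stage}. The result is
\begin{equation}\label{eq:new}
 \E\sum_{v\in S\cap A}\bigl(\xi_v^\circ-\xi_v(\alpha_A\mid\omega)\bigr)_+
 \le K_0+Csm.
\end{equation}

\smallskip\noindent
\emph{Step 7: conclusion.}
Put $c_*=(1-3\varepsilon)/(1-s)\in[\frac34,2]$. Combine \eqref{eq:Aprime},
\eqref{eq:swap} and \eqref{eq:new} with \eqref{eq:K0} and \eqref{eq:rare}. We obtain
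\[
 \frac1s\E\sum_{v\in S\cap A}\psi\bigl(\xi_v(\alpha_A\mid\omega)\bigr)
 \ge c_*\E r-Csm\,\E l-C(\varepsilon\Psi+s\Delta+m)-\cE.
\]
The new level is $\Lambda+2j$, and $(x-\Lambda-2j)_+\ge\psi(x)-2j$. Chernoff's bound
gives $\Pp(|S\cap A|>2sm)\le\e^{-sm/3}$, so
$\frac3s\E[j|S\cap A|]\le6m\E j+1$. Since $Cs\le c_*$ and $6\le8c_*$, we conclude
that
\[
 \frac1s\E\Psi_\omega-\frac1s\E\bigl[j|S\cap A|\bigr]
 \ge c_*\E\sigma-C(\varepsilon\Psi+s\Delta+m)-\cE.
\]
Now \eqref{eq:score} gives \eqref{eq:step-Psi}. This proves
Proposition~\ref{prop:step}.\qed

\section{Proof of Theorem A: subpolynomial growth}\label{sec:proofA}

We may assume that the degree $M$ is large and that $D_M\ge100$. We keep the
parameters \eqref{eq:parameters} and write $q=q_M$. We must show that
$\log D_M\le C\Lambda_*$.

\subsection{The initial state}

The following lemma ensures that only polynomially many levels are needed.

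\begin{lemma}\label{lem:band}
There are $n$ and an $M$-homogeneous polynomial $P$ on $\C^n$ with
\[
 \|P\|_\infty\le1,\qquad\|a(P)\|_q\ge D_M/16,\qquad n\|P\|_2^2\le\e^{CM^2}.
\]
\end{lemma}

\begin{proof}
Choose an $M$-homogeneous $f$ with $\|f\|_\infty=1$ and $\|a(f)\|_q\ge D_M/2$, and
delete the variables that do not occur in it. Put $b=\e^{C_0M}$ and
$b_v=\sqrt{\pi_v}/b$, so that $\sum_vb_v\le1$ by Lemma~\ref{lem:taylor}. Let
$x_v=\log(1/b_v)$. For each exponent $\alpha$ put $x^*=\max_{v\in S}x_v$ and
$\bar x=M^{-1}\sum_v\alpha_vx_v$. Then
\[
 \sum_\alpha|a_\alpha|^2\e^{x^*}\le\sum_v\frac{\pi_v}{b_v}\le b^2,
 \qquad
 \sum_\alpha\e^{-M\bar x}\le\Bigl(\sum_vb_v\Bigr)^M\le1.
\]
Write $|a_\alpha|^q=(|a_\alpha|^2\e^{\bar x})^{M/(M+1)}(\e^{-M\bar x})^{1/(M+1)}$.
By H\"older's inequality, the exponents with $x^*-\bar x\ge2\log b$ contribute at
most $1$ to $\sum|a_\alpha|^q$. For every other exponent, the numbers $x_v$ with
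$v\in S$ lie in an interval of length $r:=2M\log b$.

Cut the real line into intervals of length $2r$, with a uniformly random shift.
Group the variables according to the interval that contains $x_v$. Let $f^{(c)}$ be
the sum of the terms of $f$ that use only variables of the group $c$. For some
shift, $\sum_c\|a(f^{(c)})\|_q^q\ge\frac12(\|a(f)\|_q^q-1)$. Hence
$\sum_c\|a(f^{(c)})\|_q\ge D_M/8$.

Multiply each group of variables by an independent uniform $M$th root of unity and
average. This turns $f$ into $\sum_cf^{(c)}$. The summands are homogeneous and
depend on disjoint sets of variables, so
$\sum_c\|f^{(c)}\|_\infty=\|\sum_cf^{(c)}\|_\infty\le1$. The numbers
$\sigma_c=\|f^{(c)}\|_\infty+\sum_{v\in c}b_v$ therefore have sum at most $2$. For
some group $c$, the polynomial $P=f^{(c)}/\sigma_c$ has $\|a(P)\|_q\ge D_M/16$. If
this group has $n$ variables, then
\[
 \|P\|_2^2\le b^2\frac{\sum_{v\in c}b_v^2}{(\sum_{v\in c}b_v)^2}
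 \le\frac{b^2\e^{2r}}n.\qedhere
\]
\end{proof}

Fix such a $P$. For its nonzero coefficients define $u=u(\alpha)$ by
$|a_\alpha|^2=\e^{-(M+1)u}$. Then $|a_\alpha|^q=|a_\alpha|^2\e^u=\e^{-Mu}$. The
exponents with $u\ge\log n$ contribute at most $1$ to $\sum|a_\alpha|^q$, since
there are at most $n^M$ of them. By Lemma~\ref{lem:band}, those with
$u\le\log n-CM^2$ also contribute at most $1$. Let $\Sigma$ be the contribution of
the remaining exponents, so that
\begin{equation}\label{eq:Sigma}
 \Sigma\ge D_M/16-2\ge1.
\end{equation}
Draw $\alpha$ among them with probability $|a_\alpha|^q/\Sigma$. This probability
equals $\e^\ell|a_\alpha|^2$, where $\ell=u-\log\Sigma$. Put
\[
 \Lambda_0=\Lambda_*+\lceil\ell_+\rceil.
\]
The random integer $\Lambda_0$ takes at most $M^3$ values, and each pair
$(\Lambda_0,\alpha)$ has probability at most $\e^{\Lambda_0}|a_\alpha|^2$. Since
$\E\e^{-\ell}\le1$, we have $\E\Lambda_0\le\Lambda_*+\E\ell+2$. Also
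$H(\alpha)\ge M\E u$. Therefore
\begin{equation}\label{eq:initial}
 \frac1MH(\alpha\mid\Lambda_0)\ge\E\Lambda_0+\log\Sigma-\Lambda_*-3.
\end{equation}
The initial state is the random triple $(P,\law(\alpha\mid\Lambda_0),\Lambda_0)$.

\subsection{Iteration}

Put $d_i=Ms^i$, and let $N$ be the largest integer with $d_N\ge\log^{40}M$. Then
\[
 d_N\le\log^{41}M,\qquad N\le7\Lambda_*.
\]
Apply Proposition~\ref{prop:step} $N$ times, each time to the current state. Let
$\omega_i$ consist of $\Lambda_0$ and the first $i$ outcomes. The $i$th state
$(f_i,\mu_i,\Lambda_i)$ is a function of $\omega_i$, and
$\Lambda_i=\Lambda_0+2(j_1+\dots+j_i)$. Its variables form an $s^i$-sample $A_i$
independent of $\alpha$, and $\mu_i=\law(\alpha_{A_i}\mid\omega_i)$. Its degree
$m_i$ has mean $d_i$. Write $h_i,H_i,\Psi_i,\Delta_i,\cE_i$ for its other
quantities. A bar denotes the expectation divided by $d_i$; for example,
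$\bar\Psi_i=\E\Psi_i/d_i$.

Let $p(\omega_i)$ be the density of $\omega_i$ with respect to the following
reference measure: the law of the random sets, Haar measure for the chosen points,
and counting measure for the integers. This measure has total mass at most
$M^3(M+1)^{3i}$. We have
\begin{equation}\label{eq:global-density}
 p(\omega_i)\,\mu_i(\beta)\le4^i\e^{\Lambda_i-j_1-\dots-j_i}|a_\beta(f_i)|^2.
\end{equation}
Indeed, this is true for $i=0$. It is equivalent to
$p(\omega_i)\e^{h_i}\le4^i\e^{\Lambda_0+j_1+\dots+j_i}$, so \eqref{eq:density}
carries it from $i$ to $i+1$.

\begin{lemma}\label{lem:recurrence}
Put $\Gamma_i=\E[j_{i+1}|S\cap A_{i+1}|]/d_{i+1}$. For $0\le i<N$,
\begin{align}
 \bar H_{i+1}&\ge\bar H_i+\bar\Delta_i-CL,\label{eq:rec-H}\\
 \bar\Psi_{i+1}&\ge(1-C/\Lambda_*)\bar\Psi_i+\Gamma_i-Cs\bar\Delta_i-C.
 \label{eq:rec-Psi}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:global-density} and $N=o(\log M)$,
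\begin{equation}\label{eq:h-tail}
 \E\e^{h_i-\Lambda_i}\le4^iM^3(M+1)^{3i}\le M^{-10}\e^{\log^2M}.
\end{equation}
The states that are not regular thus cause an additional mean loss of at most
$CL(\log^{30}M+M^{-9})\le d_i$ in \eqref{eq:step-Psi}. It remains to show that
$\bar\cE_i\le1$.

Lemma~\ref{lem:rough} gives $\Psi_i\le Cm_i\log^2M+C+m_i(h_i-\Lambda_i)_+$. Hence
$\bar\Psi_i\le C\log^2M$ by \eqref{eq:h-tail}. Put
$x_i=\E(m_i\Lambda_i-H_i)/d_i$. By \eqref{eq:H-Psi},
\[
 \bar\cE_i\le(x_i+\bar\Psi_i+2)/\log^6M.
\]
We have $x_0\le\Lambda_*+3$ by \eqref{eq:initial}. If $x_i\le\log^3M$, then
$\bar\cE_i\le1$, and \eqref{eq:step-H} gives
$x_{i+1}\le x_i+2J+CL+1\le x_i+C\log M$. Since $N\le\log M$, induction shows that
$x_i\le\log^3M$ for all $i\le N$.
\end{proof}

\subsection{The final state}

The last state has polylogarithmic mean degree. However, conditioning on the
integers in $\omega_N$ may have raised $h_N$ too much for a direct use of
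Lemma~\ref{lem:rough}. We first remove that conditioning.

\begin{lemma}\label{lem:final}
We have $\bar\Psi_N\le C\Lambda_*$.
\end{lemma}

\begin{proof}
Put $\beta=\alpha_{A_N}$, and let $y\in\T^{A_N^c}$ collect the chosen points. Each
reduction fixes two blocks of variables, so $y$ has $2N$ blocks. For
$t\in\T^{2N}$, let $t\cdot y$ be the blockwise rotation of $y$. As the recorded
degrees vary, $a_\beta(f_N)$ runs through the values at $y$ of the multihomogeneous
parts of $P_\beta$. There are at most $(M+1)^{2N}$ such parts, and the sum of their
squared moduli is
\[
 \mathcal Q_\beta(y)=\int_{\T^{2N}}|P_\beta(t\cdot y)|^2\,dt.
\]
Given $(\omega_N,\beta)$, draw $t$ with density
$|P_\beta(t\cdot y)|^2/\mathcal Q_\beta(y)$. This density is at most $(M+1)^{2N}$
by Cauchy--Schwarz. So $I(\beta;t\mid\omega_N)\le2N\log(M+1)\le d_N$. Let $\theta$
consist of the random sets and the point $y'=t\cdot y$. It is a function of
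$(\omega_N,t)$. By \eqref{eq:learn} and \eqref{eq:forget},
\begin{equation}\label{eq:final1}
 \E\sum_{v\in S(\beta)}\bigl(\xi_v(\beta\mid\omega_N)-\xi_v(\beta\mid\theta)\bigr)_+
 \le3d_N.
\end{equation}

Sum \eqref{eq:global-density} over the recorded degrees, and over all
$(\Lambda_0,j_1,\dots,j_N)$ with a given value of $\Lambda_N$. Use
$\sum_{j\ge0}\e^{-j}\le2$. Given the random sets, $(y,\beta,\Lambda_N)$ then has
density at most $8^N\e^{\Lambda_N}\mathcal Q_\beta(y)$. By rotation invariance of
Haar measure, $(y',\beta,\Lambda_N)$ has density at most
$8^N\e^{\Lambda_N}|P_\beta(y')|^2$.

Apply Lemma~\ref{lem:rough} to $(\theta,\beta)$ and $f_\theta=P(\cdot,y')$, and let
$\ell$ now denote the function defined there. Summing the last density bound over
the levels gives
\[
 \Pp(\Lambda_N\le\ell-N\log8-x\mid\theta,\beta)\le2\e^{-x}.
\]
Consequently
\begin{equation}\label{eq:final2}
 \E\bigl[|S(\beta)|(\ell-\Lambda_N)_+\bigr]\le CNd_N.
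\end{equation}
Finally, expand $|\beta|=\sum_v\alpha_v\one_{v\in A_N}$ and use the concavity of
$\log^2$ on $[\e,\infty)$. This gives
$\E[|\beta|\log^2(2+|S(\beta)|)]\le d_N\log^2(3+d_N)$. So Lemma~\ref{lem:rough}
yields
\[
 \E\sum_{v\in S(\beta)}\bigl(\xi_v(\beta\mid\theta)-\ell\bigr)_+
 \le Cd_N(\log\log M)^2.
\]
Adding \eqref{eq:final1} and \eqref{eq:final2} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $\Gamma=\sum_{i<N}\Gamma_i$. At step $i$ the quantity
$\E[\Lambda_i|S\cap A_i|]/d_i$ increases by exactly $2\Gamma_i$. Hence
\eqref{eq:H-Psi} and Lemma~\ref{lem:final} give
\[
 \bar H_N\le\E\Lambda_0+2\Gamma+C\Lambda_*.
\]
By \eqref{eq:initial}, $\bar H_0\ge\E\Lambda_0-\Lambda_*-3$. Summing
\eqref{eq:rec-H}, we obtain
\[
 \sum_{i<N}\bar\Delta_i\le CL\Lambda_*+2\Gamma.
\]
Since $N\le7\Lambda_*$, the product $(1-C/\Lambda_*)^N$ is at least an absolute
constant $c>0$. Iterating \eqref{eq:rec-Psi} gives
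\[
 \bar\Psi_N\ge c(\bar\Psi_0+\Gamma)-Cs\sum_{i<N}\bar\Delta_i-CN
 \ge c\bar\Psi_0+(c-2Cs)\Gamma-C\Lambda_*.
\]
For large $M$ the coefficient of $\Gamma$ is nonnegative. Lemma~\ref{lem:final} now
shows that $\bar\Psi_0\le C\Lambda_*$. On the other hand, \eqref{eq:H-Psi} and
\eqref{eq:initial} give $\bar\Psi_0\ge\log\Sigma-\Lambda_*-5$. Thus
$\log\Sigma\le C\Lambda_*$, and by \eqref{eq:Sigma}
\[
 \log D_M\le C\,\frac{\log M}{\log\log M}.
\]
The finitely many smaller degrees $M\ge3$ are covered by enlarging $C$.
\end{proof}

\begin{remark}
The rate is set by the term $(m+t)/\sqrt\Lambda$ in
Proposition~\ref{prop:transport}. It limits the reduction factor $L$ to a power of
the level $\Lambda_*$. The total loss is then of order
$\Lambda_*+\log M/\log\Lambda_*$, which explains the choice \eqref{eq:parameters}.
We have no reason to think that this rate is sharp.
\end{remark}

\part{Multilinear forms, Sidon constants and the Bohr radius}

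\section{Proofs of Theorems B and C}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
An $m$-linear form on $(\ell_\infty^n)^m$ is an $m$-homogeneous polynomial in $mn$
variables, with the same coefficients and the same norm. Hence
$B_m^{\rm mult}\le D_m$, and Theorem~\ref{thm:A} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We insert Theorem~\ref{thm:A} into the deductions of \cite[Sections~7 and~8]{PT}.
For $n\ge m^2$, the number of monomials of degree $m$ is at most
$\e^{1/2}n^m/m!$. H\"older's inequality and $(m-1)!\le m^{m-1}$ give
\[
 \Sid_{m,n}\le D_m\Bigl(\frac{\e^{1/2}n^m}{m!}\Bigr)^{(m-1)/(2m)}
 \le\e^{1/4}D_m\sqrt{\frac{n^{m-1}}{(m-1)!}}.
\]
This proves the first assertion.

For the second we use \cite[Proposition~8.2]{PT}. It states that if
$D_m\le Km^\beta$ for all $m$, where $\beta\ge0$, and if $a>2\beta+\frac32$, then
\[
 \mathfrak b_n\ge\sqrt{\frac{\log n-a\log\log n}n}
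\]
for all large $n$. By Theorem~\ref{thm:A}, every $\beta>0$ is admissible, and hence
so is every $a>\frac32$. Expanding the square root shows that the upper limit in
Theorem~\ref{thm:C} is at most $a/2$. Let $a$ decrease to $\frac32$.
\end{proof}

\end{document}
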